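\documentclass[11pt]{article}
\usepackage{times,fullpage}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{A quantum algorithm for volume estimation\\ with subquadratically many membership queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K\subset\R^n$ be a convex body. A membership query names a point and is told
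whether the point lies in $K$. We give a bounded-error quantum algorithm that
estimates the volume of $K$ to any constant relative error with $\tO(n^{31/16})$
membership queries. The best previous quantum bound was $\tO(n^{5/2})$. Randomized
algorithms are known to need $\widetilde\Omega(n^2)$ queries, so this settles the
question of whether volume estimation has a polynomial quantum speedup in the
dimension. For relative error $\eps$ our bound is
$\tO(n^{31/16}+n^{7/4}/\sqrt\eps+n^{3/2}/\eps)$.

The main step is to round $K$ without estimating a covariance matrix. We show that
the directions in which a log-concave distribution on $K$ is long can be learned
from polylogarithmically many samples, by perturbing the samples and projecting
them onto a body built from $K$.

The algorithm rests on Bernstein--Vazirani sampling of normal vectors, recovery
of a matrix of small effective rank from random probes, and an accelerated method
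for increasing entropy.
\end{abstract}

\section{Introduction}
Let $B$ be the Euclidean unit ball of $\R^n$, and let $K$ be a convex body with
$B\subseteq K\subseteq\kappa B$ for a known $\kappa$. The \emph{membership oracle}
of $K$ maps $\ket{x}\ket{b}$ to $\ket{x}\ket{b\oplus 1_K(x)}$. The \emph{volume
estimation} problem asks for a number within a factor $1\pm\eps$ of $\vol(K)$. This
paper concerns the number of quantum queries needed to solve it.\footnote{Factors
polylogarithmic in $n$, $\kappa$ and $1/\eps$ are suppressed by $\tO$.}

Dyer, Frieze and Kannan \cite{DFK91} gave the first randomized polynomial-time
algorithm. Current algorithms have two parts. They first \emph{round} $K$, that is,
find coordinates in which $K$ contains a unit ball and most of its volume is not
far from that ball. They then anneal from a distribution concentrated in the ball
to the uniform distribution. The best randomized bound is $\tO(n^3/\eps^2)$
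\cite{CV18,LPST26}. Rademacher and Vempala \cite{RV08} proved that
$\widetilde\Omega(n^2)$ queries are necessary for a small constant $\eps$ and
polynomial $\kappa$; Vempala \cite{Vem26} recently gave another proof.

The first quantum algorithm is due to Chakrabarti et al.\ \cite{CCH23}, and it was
improved in \cite{CH23,CAG26}. The best bound so far is
$\tO(n^{5/2}+n^{3/2}/\eps)$, by R.~Zhang \cite{Zha26}, who also proved a lower
bound of $\Omega(n)$. Every one of these upper bounds lies above the classical
lower bound. It has therefore been open whether quantum queries provably reduce
the dependence on the dimension.

We show that they do. Our algorithm makes
\[
\tO\left(n^{31/16}+\frac{n^{7/4}}{\sqrt\eps}+\frac{n^{3/2}}{\eps}\right)
\]
queries (Theorem~\ref{thm:main}). This is $\tO(n^{31/16})$ whenever
$\eps\ge n^{-3/8}$, and it is $\tO(n^2+n^{3/2}/\eps)$ for every $\eps$. A polynomial
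separation from randomized algorithms follows (Corollary~\ref{cor:sep}). We do not
close the gap to the $\Omega(n)$ lower bound, and we bound only the number of
queries.

\subsection{Our techniques}
We borrow the first step of the strategy by which Lee, Santha and S.~Zhang \cite{LSZ21} solve graph
problems with cut queries. They use the Bernstein--Vazirani algorithm \cite{BV97}
to turn an oracle that returns a number into one that returns a vector. With that
oracle, a matrix with sparse rows can be recovered from a few random probes.
Rounds of such partial learning then solve the problem, although the whole graph
is never learned.

For a convex body, the vector that Bernstein--Vazirani sampling returns is the
normal of a separating hyperplane. It costs $\tO(1)$ membership queries, and
consequently a projection onto the body costs $\tO(n)$ queries
\cite{AGGW20,CCLW20}. The matrix we need is the rounding map. Earlier algorithms
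obtain it from the covariance of about $n$ random points, at a price of at least
$n$ queries per point. We build it mostly from normals, in three steps.

First, we probe $K$ with Gaussian points and make a rank-one change to the
coordinates whenever a probe lands outside. For a parameter $G$, after
$\tO(n^2/G^2)$ probes $K$ contains a unit ball and each of its centrally symmetric
subsets has Gaussian width at most $w=\tO(nG)$. Small width takes the place of
sparsity: informally, $K$ can extend to distance $\rho$ in only about $w/\rho$
directions at once.

Second, we learn in which directions a given distribution on $K$ is long. Add
Gaussian noise of scale $\rho$ to a typical point, and project the result onto a
set of width about $w$ that contains the point. The averaged Jacobian of this
projection has trace $\tO(w/\rho)$, so $\tO(w/\rho)$ random probes find the
subspace on which it is large. An integration by parts shows that this subspace
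carries most of the variance of the distribution. Hence $\tO(1)$ samples are
enough to learn polynomially many directions.

Third, we must deal with the fact that we cannot afford even one uniform sample
until $K$ is rounded. We sample instead from the distribution of largest entropy
that stays within distance about $R$ of the current centre, learn its long
directions, contract them, and repeat. Successive rounds move in nearly orthogonal
directions, and so $\tO((w/R)^{2/3})$ rounds reach the uniform distribution.
Balancing the three costs gives the exponent $31/16$.

\subsection{Related work}
The reduction from separation to quantum membership queries is due to van
Apeldoorn et al.\ \cite{AGGW20} and Chakrabarti et al.\ \cite{CCLW20}. It uses
Jordan's gradient algorithm \cite{Jor05}, the real-valued form of
Bernstein--Vazirani. It is known to give the volume of a centred ellipsoid with
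$\tO(n)$ queries; see \cite{Sen26}.

Our annealing routine (Lemma~\ref{lem:cool}) is assembled from known ideas. It
uses Gaussian cooling \cite{CV18} and quantum annealing \cite{WA08}. From
\cite{Zha26} it takes two devices: reflections that need only warm-start mixing,
and the accumulation of logarithms of ratios in one phase. Dimension-free sampling
for Lipschitz potentials appears in \cite{GLL22}. We include a proof because we
need a cost of $\tO(nR)$ for a body of radius $R$, whereas the corresponding bounds
of \cite{CAG26} have an additive term $n^2$.

Our first step combines centre-of-gravity cuts \cite{BV04} with a search for an
analogue of the $\ell$-position of Banach space theory \cite{Pis89}. Rounding by
repeated partial contractions is used in \cite{JLLV26,LPST26}, with a number of
samples that grows to about $n$. Bounding the error of a projection by Gaussian
width is standard in sparse recovery \cite{CJ13}. The exponent $2/3$ in the third
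step was suggested by acceleration with a ball optimization oracle \cite{CJJ20}.

\subsection{Organization}
Section~\ref{sec:pre} collects the tools and proves the annealing lemma.
Sections~\ref{sec:narrow} and~\ref{sec:cover} carry out the first two steps.
Section~\ref{sec:vol} gives the third step and the main theorem, and
Section~\ref{sec:end} lists open problems.

\section{Preliminaries and primitives}\label{sec:pre}
Fix $0<\eps<1/2$ and put $L=\lceil\log(2n\kappa/\eps)\rceil$. After multiplying $K$
by a cube $[-1,1]^m$ of polylogarithmic dimension, we may assume that $n$ exceeds
any fixed constant and any fixed power of $L$. A quantity is \emph{negligible} if
it is $e^{-\Omega(L^2)}$, and \emph{w.h.p.}\ means except with negligible
probability. A sum of $e^{O(L)}$ negligible terms is negligible, so we treat
samples with negligible total variation error as exact. An algorithm is halted if
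it exceeds its stated query bound.

As in \cite{CCH23}, we allow real arithmetic and registers with state space
$L^2(\R^n)$. Such registers occur only in Lemma~\ref{lem:cool}, and they can be
removed. The query operator is strongly continuous in $K$, and the admissible
bodies form a compact set in the Hausdorff metric. The states reached by a fixed
circuit thus form a compact set, and a fine enough finite grid approximates them
uniformly with no extra queries.

The letters $g,\gamma$ denote standard Gaussian vectors. We write $|x|$ for the
Euclidean norm, $\|x\|_T=\inf\{s>0:x\in sT\}$ for the gauge of $T$, and
$|x|_M^2=x^TM^{-1}x$ for a matrix $M\succ0$. The \emph{width} of $T$ is
$\omega(T)=\E\max_{x\in T}\ip gx$. It does not increase under linear contractions.
For $c\in K$, the \emph{symmetric part of $K$ at $c$} is
\[
K_c=\{x: c+x\in K\text{ and }c-x\in K\}\enspace.
\]

\begin{fact}\label{fact:lc}
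Let $X$ have a log-concave density.
\begin{enumerate}
\item[(a)] \cite{LV07} If $X$ is real with standard deviation $\sigma$, then its
density is at most $1/\sigma$, $\Pr[X\le\E X]\ge1/e$, and
$\Pr[|X-\E X|>t\sigma]\le e^{1-t}$.
\item[(b)] \cite{Bor74} If a norm satisfies $\Pr[\|X\|\le r]\ge2/3$, then
$\Pr[\|X\|>tr]\le2^{-t/2}$ for $t\ge1$.
\item[(c)] \cite{Kla23} If $X\in\R^n$ has identity covariance, then
$\Var f(X)\le\Gamma\,\E|\nabla f(X)|^2$ for all Lipschitz $f$, where
$1\le\Gamma=O(\log n)$.
\item[(d)] \cite{EL14}, \cite[Section 1.2]{BK25} If $X\in\R^n$ has mean zero and
covariance $\Sigma$, then for every gauge, symmetric or not, $\E\|X\|$ and
$\E\|\Sigma^{1/2}g\|$ are within a factor $O(\log n)$ of each other.
\item[(e)] \cite{BL96} If the density $\pi$ is $e^{-\lambda|x|^2/2}$ times a
log-concave function, then $\Var f(X)\le\E|\nabla f(X)|^2/\lambda$ and
$\Pr[\,||X|-\E|X||>t\,]\le2e^{-\lambda t^2/2}$. If $A_1,A_2$ are at distance
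$\delta\le1/\sqrt\lambda$, the rest of the space has measure
$\Omega(\delta\sqrt\lambda)\min\{\pi(A_1),\pi(A_2)\}$.
\end{enumerate}
\end{fact}

\begin{fact}[Pisier {\cite[Chapter 2]{Pis89}}]\label{fact:pisier}
Let $T\subset\R^n$ be an origin-symmetric convex body, let $q:\R^n\to T$ be
measurable, and put $H=\E[q(\gamma)\gamma^T]$. Then $\E\|Hg\|_T=O(\log n)$.
\end{fact}

\begin{fact}[McCann \cite{McC97}]\label{fact:mccann}
Any two compactly supported densities of finite entropy have a coupling $(X,X')$
for which the differential entropy of $(1-s)X+sX'$ is concave in $s\in[0,1]$.
\end{fact}

The next lemma is our Bernstein--Vazirani primitive. Sections~\ref{sec:narrow}
and~\ref{sec:cover} use quantum queries only through it.

\begin{lemma}[\cite{AGGW20,CCLW20}]\label{lem:bv}
Let $T$ be a convex body with a membership oracle and
$e^{-O(L)}B\subseteq T\subseteq e^{O(L)}B$, and let $\delta\ge e^{-O(L^2)}$. A
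quantum algorithm can do the following w.h.p.
\begin{enumerate}
\item Given $z\notin T$, find with $\tO(1)$ queries a unit vector $\nu$ such that
$\ip\nu{x-z}\le\delta$ for all $x\in T$.
\item Given $z$ with $|z|\le e^{O(L)}$, find with $\tO(n)$ queries the Euclidean
projection of $z$ onto $T$, up to error $\delta$.
\end{enumerate}
\end{lemma}

Item 2 is the convex minimization algorithm of those papers, applied to the
strongly convex function $|x-z|^2$. Our other primitive is annealing. Let
$\mu_\lambda$ be the distribution with density proportional to
$e^{-\lambda|x|^2/2}1_K(x)$.

\begin{lemma}[Cooling]\label{lem:cool}
Let $B\subseteq K\subseteq RB$ with $R\le n^{O(1)}$.
\begin{enumerate}
\item For $0\le\lambda\le100n$, a sample of $\mu_\lambda$ can be drawn with
$\tO(nR)$ quantum queries.
\item W.h.p., $\vol(K)$ can be estimated to relative error $\eps/2$ with
$\tO(nR/\eps)$ quantum queries.
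\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A soft wall.} Put $V(x)=2n\max\{\|x\|_K-1,0\}$, which is convex and
$2n$-Lipschitz. Let $\pi_\lambda=e^{-V(x)-\lambda|x|^2/2}/Z_\lambda$ be a
probability density. We have $e^{-V}=\int_0^\infty2ne^{-2nt}1_{(1+t)K}\,dt$, and
dilating a set by $1+t$ multiplies its centred Gaussian measure by at most
$e^{nt}$. Therefore
\begin{equation}\label{eq:wall}
\pi_\lambda(K)\ge\tfrac12,\qquad \pi_\lambda(\|x\|_K>1+t)\le2e^{-nt},\qquad
\E_{\pi_\lambda}|x|^2=O(R^2)\enspace.
\end{equation}

\emph{The walk.} Let $R^{-2}\le\lambda\le100n$, $\delta=1/(nL^2)$ and
$\beta=\delta\sqrt\lambda$. From $x$ propose $x'=\sqrt{1-\beta^2}\,x+\delta g$, and
accept with probability $\min\{1,e^{V(x)-V(x')}\}$. The proposal is reversible for
the Gaussian $N(0,I/\lambda)$, so the chain is reversible for $\pi_\lambda$. Let
$P$ be its lazy version.

Take $x\sim\pi_\lambda$ and put $D=V(x)-V(x')$. A subgradient $\xi$ of $V$ at $x$
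has $|\xi|\le2n$ and $0\le\ip\xi x\le2n\|x\|_K$. Hence
$D\le200\|x\|_K/L^4-\delta\ip\xi g$, and \eqref{eq:wall} gives $\E e^{L^2D}=O(1)$.
By reversibility of the proposal, $\Pr[D<-0.01]=\E[e^D1_{D>0.01}]$, which is
negligible. So outside a set of negligible measure $\zeta$, a proposal is rejected
with probability at most $0.02$.

Two points outside that set at distance at most $\delta$ have non-lazy transition
laws within total variation $0.54$. Given a set $A$, let $A_1$ and $A_2$ consist of
the non-exceptional points of $A$ and of its complement that cross to the other
side with probability less than $1/5$. These sets are at distance at least
$\delta$. By Fact~\ref{fact:lc}(e), the ergodic flow out of $A$ is
$\Omega(\beta\pi_\lambda(A))-\zeta$ whenever $\pi_\lambda(A)\le1/2$. Thus for
$s=\sqrt\zeta$ the $s$-conductance is $\Phi_s=\Omega(\beta)$. From a start with
density at most $W\pi_\lambda$, the total variation error after $t$ steps is at most
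$Ws+W(1-\Phi_s^2/2)^t$ \cite{LS93}. It follows that for some $t=\tO(n^2/\lambda)$,
\begin{equation}\label{eq:mix}
\|P^tf-\E_{\pi_\lambda}f\|_{L^2(\pi_\lambda)}\text{ is negligible for every }
f:\R^n\to[0,2]\enspace.
\end{equation}
Here we applied the mixing bound to the density proportional to $(1+f)\pi_\lambda$,
and used boundedness to pass from $L^1$ to $L^2$.

\emph{The schedule.} Start at $\lambda_0=100n$ and lower $\sqrt{\lambda_j}$ in steps
of $1/(L^3R)$, the last possibly shorter, to a final value $\lambda_m\ge R^{-2}$.
Write $\pi_j,Z_j,\E_j$ for the objects at $\lambda_j$. Put $U=|x|^2/2$,
$d_j=\lambda_j-\lambda_{j+1}$, and
\[
\mathcal G_j=\{x: d_j|U(x)-\E_jU|\le0.1\}\enspace.
\]
By \eqref{eq:wall} and Fact~\ref{fact:lc}(e), $d_jU$ is w.h.p.\ within $O(1/L)$ of
its mean under each of $\pi_j$ and $\pi_{j+1}$. The two means differ by
$O(L^{-6})$, because
$-\frac{d}{d\lambda}\E_{\pi_\lambda}U=\Var_{\pi_\lambda}U=O(R^2/\lambda)$. So
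$\mathcal G_j$ holds w.h.p.\ under both measures, and on it
$\pi_{j+1}/\pi_j\in[1/2,2]$.

\emph{Quantum annealing.} Write $\ket{\pi_j}$ for $\sqrt{\pi_j}\in L^2(\R^n)$. The
Hermitian operator $\pi_j^{1/2}P\pi_j^{-1/2}$ has the usual block-encoding: prepare
the proposal, rotate a flag by the acceptance probability, swap the two points if
the flag is set, and undo the preparation. We suppress moves from or to the
complement of $2K$, which has negligible measure. On $2K$, bisection evaluates $V$
to negligible error with $\tO(1)$ queries. The $t$-th power of a block-encoded
Hermitian contraction can be block-encoded to negligible error with $\tO(\sqrt t)$
uses \cite{AS19,GSLW19}. Let $E_j$ be this power, for the $t$ of \eqref{eq:mix}. It
costs $\tO(n/\sqrt{\lambda_j})$ queries.

Apply \eqref{eq:mix} to $\sqrt{\pi_{j\pm1}/\pi_j}$, restricted to $\mathcal G_j$ or
$\mathcal G_{j-1}$ respectively. Up to negligible error, $E_j$ acts on
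$\ket{\pi_j}$ and $\ket{\pi_{j\pm1}}$ as the projector onto $\ket{\pi_j}$. We can
therefore apply phase rotations about $\ket{\pi_j}$ and $\ket{\pi_{j+1}}$ to any
combination of the two with polynomially bounded coefficients. Their overlap is at
least $1/2$, so fixed-point amplitude amplification \cite{YLC14} moves from one to
the other with $\tO(1)$ rotations. The state $\ket{\pi_0}$ is negligibly far from
a known Gaussian state. A pass through the schedule thus costs
$\sum_j\tO(n/\sqrt{\lambda_j})=\tO(nR)$ queries.

For item 1, take $\lambda_m=\max\{\lambda,R^{-2}\}$ and measure $\ket{\pi_m}$.
Accept the outcome $x$ with probability
$1_K(x)e^{(\lambda_m-\lambda)(|x|^2-R^2)/2}$, and otherwise repeat. An attempt
succeeds with probability at least $1/4$.

\emph{The volume.} Take $\lambda_m=R^{-2}$. For any $f:\R^n\to[0,1]$,
\eqref{eq:mix} shows that $\ket{\pi_j}$ is, up to negligible error, an eigenvector
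of $E_jfE_j$ with eigenvalue $\E_jf$. Phase estimation therefore finds $\E_jf$ to
constant accuracy without disturbing the state. In a first pass we use this with
$f=1_{U\le b}$, and bisect on $b$, to find numbers $b_j$ with
$d_j|b_j-\E_jU|\le0.2$. Put
\[
f_j=\min\{1,\tfrac12e^{d_j(U-b_j)}\}\quad(j<m),\qquad
f_m=\tfrac12e^{U/R^2}1_K,\qquad p_j=\E_jf_j\in[\tfrac14,1]\enspace.
\]
Then $\vol(K)=2p_mZ_m$. Up to negligible relative error,
$Z_{j+1}/Z_j=2e^{d_jb_j}p_j$ and $Z_0=(2\pi/\lambda_0)^{n/2}$. It remains to find
$\theta=\sum_j\ln p_j$ to within $\eps/4$.

Apply to $E_jf_jE_j$ a polynomial approximating a constant multiple of $\ln$ on
$[1/5,1]$, and then Hamiltonian simulation \cite{GSLW19}. This gives a controlled
phase $e^{i\tau\ln p_j}$ on $\ket{\pi_j}$ with $\tO(1+\tau)$ uses of $E_j$. With a
single control qubit for all $j$, one pass prepares
$(\ket0+e^{i\tau\theta}\ket1)/\sqrt2$ at cost $\tO((1+\tau)nR)$. As
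$|\theta|=O(m)$, it suffices to estimate this phase to constant accuracy for each
power of two $\tau$ between $\Theta(1/m)$ and $\Theta(1/\eps)$.
\end{proof}

\section{Learning a narrow position}\label{sec:narrow}
\begin{definition}[Narrow body]
For $n\le w\le n^2$, a convex body $K$ is \emph{$w$-narrow} if $B\subseteq K$ and
$\omega(K_c)\le w$ for every $c\in K$.
\end{definition}

A $w$-narrow body lies in $3wB$. Indeed, if $x\in K$ then $K_{x/2}$ contains the
segment $[-x/2,x/2]$, whose width is $|x|/\sqrt{2\pi}$.

Algorithm~\ref{alg:narrow} finds a narrow position. It keeps a matrix $W$ that
defines the coordinates, and a known log-concave density $p$ whose mean is the
centre. Put $K'=K/2$. Since $K'+B/2\subseteq K$, Lemma~\ref{lem:bv} with
$\delta=1/2$ separates any $z\notin K$ exactly from $K'$.

\begin{algorithm}[ht]
\caption{Narrow$(G)$}\label{alg:narrow}
\textbf{Input:} A membership oracle for $K$, and $L^2\le G\le n^{1/4}$.\\
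\textbf{Output:} An affine map that makes $K$ $\tO(nG)$-narrow.
\begin{algorithmic}[1]
\State $\eta\gets G^2/n$, \ $W\gets I/\kappa$, \ $Q\gets\kappa B$, \ $A\gets$ the zero function
\Repeat
  \State $c\gets$ the mean of the density $p\propto e^{\eta A}1_Q$
  \State Draw $g$ and query the probe $z=c+W^{-1}g$
  \If{$z\notin K$}
    \State Find a unit vector $\nu$ such that $s(x)=\ip\nu{z-x}$ is nonnegative on $K'$
    \If{$s(c)\le\frac1{100}\sqrt{\Var_ps}$}
      \State $Q\gets Q\cap\{s\ge0\}$ \Comment{a \emph{cut}}
    \Else
      \State $a\gets s/s(c)$, \ $y\gets\nu/s(c)$, \ $v\gets(W^{-1})^Ty$
      \State $u\gets\eta g$ if $|v|\le1/G$, and $u\gets\eta Gv/|v|$ otherwise
      \State $W\gets W+uy^T$, \ $A\gets A+a$ \Comment{an \emph{update}}
    \EndIf
  \EndIf
\Until{$L^2$ consecutive probes lie in $K$}
\State \Return $x\mapsto W(x-c)$
\end{algorithmic}
\end{algorithm}

W.h.p.\ every separation call succeeds and every probe has $|g|\le2\sqrt n$. We
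assume this below.

\begin{lemma}\label{lem:count}
Narrow makes $O(nL)$ cuts and $O(nL/\eta)$ updates. For every $x\in K'$, we have
$\eta A(x)=O(nL)$ throughout, and $0\le a(x)=O(nL)$ in every update.
\end{lemma}

\begin{proof}
Consider the run up to the moment when $N=C_0nL/\eta$ updates have been made, for
a constant $C_0$ chosen below. Let $Z=\int_Qe^{\eta A}$. By Fact~\ref{fact:lc}(a),
a cut removes at least a fraction $1/e-1/100>1/3$ of $Z$. In an update, $a$ has
mean $1$ and standard deviation at most $100$ under $p$. As $\eta\le n^{-1/2}$ is
small, the update multiplies $Z$ by $\E_pe^{\eta a}\le e^{2\eta}$. After $r$ cuts,
\[
Z\le\kappa^n\vol(B)\,(2/3)^re^{2\eta N}\enspace.
\]
Fix $x\in K'$. The ball $B_x=x/2+B/4$ lies in $K'\subseteq Q$. Each function $a$ is
affine and nonnegative on $B/2$, so $a\ge a(x)/2\ge0$ on $B_x$. Thus
$Z\ge4^{-n}\vol(B)e^{\eta A(x)/2}$. Comparing the two bounds gives $r=O(nL)$,
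$\eta A(x)=O(nL)$ and $p(B_x)\ge e^{-O(nL)}$. In each update we then have
$\Pr_p[a\ge a(x)/2]\ge e^{-O(nL)}$, and the tail bound of Fact~\ref{fact:lc}(a)
gives $a(x)=O(nL)$.

It remains to show that $N$ updates cannot occur. An update multiplies $\det W$ by
$1+\ip uv$. This is at least $1+\eta$ for both choices of $u$, because
$\ip vg=\ip y{z-c}=1$. In particular $W$ stays invertible. On the other hand
$|u|\le2$, and $|y|\le2a(0)$ because $a(x)=a(0)-\ip yx$ is nonnegative on $B/2$.
After $N$ updates we would have
\[
\kappa^{-n}e^{C_0nL/2}\le\det W\le\|W\|^n\le(C_0nL)^{O(n)}\enspace,
\]
with an absolute constant in the exponent. This is false for large $C_0$.
\end{proof}

Next we bound the effect of one update on the width of one symmetric part.

\begin{lemma}\label{lem:step}
Let $b$ be an interior point of $K'$ and $T=K'_b$. Let $q(\gamma)$ maximize
$\ip\gamma{Wx}$ over $x\in T$, and put $H=\E[q(\gamma)\gamma^T]$. An update with
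probe $g$ increases $\omega(WT)$ by at most $\eta\,a(b)\,(\|Hg\|_T+O(G))$.
\end{lemma}

\begin{proof}
Since $a(b\pm x)\ge0$ for $x\in T$, we have $|\ip yx|\le a(b)\|x\|_T$ for all $x$.
Put $\gamma'=\gamma+\ip u\gamma v$, so that $(W+uy^T)^T\gamma=W^T\gamma'$. The new
width is $\E\ip{\gamma'}{Wq(\gamma')}$, and the old width is at least
$\E\ip\gamma{Wq(\gamma')}$. The increase is therefore at most
\begin{equation}\label{eq:inc}
\E\big[\ip y{q(\gamma')}\ip u\gamma\big]
=\frac{\E\big[\ip y{q(\gamma')}\ip u{\gamma'}\big]}{1+\ip uv}\enspace.
\end{equation}
The left side is at most $a(b)|u|$. This settles the case $|v|>1/G$, where
$|u|=\eta G$.

Now let $|v|\le1/G$ and $u=\eta g$. Then $|u||v|\le2G/\sqrt n$ is small. The vector
$\gamma'$ is Gaussian with covariance $I+F$, where $F$ has Frobenius norm
$O(|u||v|)$. Its density $r$ with respect to the standard Gaussian satisfies
\[
\E(r(\gamma)-1)^2=\det(I-F^2)^{-1/2}-1=O(|u|^2|v|^2)\enspace.
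\]
The function $\ip y{q(\gamma)}\ip u\gamma$ has mean $\ip y{Hu}$ and $L^2$ norm at
most $a(b)|u|$. By Cauchy--Schwarz, the right side of \eqref{eq:inc} is at most
$\ip y{Hu}+O(a(b)|u|^2|v|)$. Finally, $\ip y{Hu}\le\eta\,a(b)\|Hg\|_T$ and
$|u|^2|v|\le4\eta^2n/G=4\eta G$.
\end{proof}

\begin{theorem}\label{thm:narrow}
Let $1\le G\le n^{1/4}$. With $\tO(n^2/G^2)$ quantum queries one can w.h.p.\ find
an invertible affine map under which $K$ is $w$-narrow, for a known $w=\tO(nG)$.
\end{theorem}

\begin{proof}
We may replace $G$ by $\max\{G,L^2\}$, and then we run Narrow$(G)$. At most $L^2$
probes are made between consecutive changes of state, so Lemma~\ref{lem:count}
gives the query bound.

W.h.p.\ the algorithm stops only in a state where a probe lies in $K$ with
probability at least $0.9$. A halfspace that does not contain $B$ has standard
Gaussian measure below $0.85$. Hence $B\subseteq W(K-c)$.

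For the width, fix $b$ and $T$ as in Lemma~\ref{lem:step}. In each iteration $H$ is
determined before $g$ is drawn. The function $g\mapsto\|Hg\|_T$ has mean
$O(\log n)\le G/2$ by Fact~\ref{fact:pisier}. It is $1$-Lipschitz, since
$\|Hx\|_T\le\E|\ip\gamma x|\le|x|$. Gaussian concentration gives
$\Pr[\|Hg\|_T>t]\le e^{-t^2/8}$ for $t\ge G$. Let $\xi$ equal $\|Hg\|_T$ when this
exceeds $G$, and $0$ otherwise. Conditioned on the past,
\[
\E e^{\xi^2/16}\le1+2e^{-G^2/16}\enspace.
\]
There are polynomially many iterations, and $G\ge L^2$. So by Markov's inequality,
except with probability $e^{-10nL}$, the sum of $\xi^2$ over all iterations is
$O(nL)$. The sum of $\xi$ is then $O(nL/G)$. Initially $\omega(WT)\le\sqrt n$. By
Lemmas~\ref{lem:count} and~\ref{lem:step}, at the end
\[
\omega(WT)\le\sqrt n+O(G)\cdot\eta A(b)+\eta\cdot O(nL)\cdot O(nL/G)=O(nGL^2)\enspace.
\]

Take a union bound over $b$ in a fixed $\frac18$-net of $K'/2$ with at most
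$(5\kappa)^n$ points. For any $x\in K'$ there is a net point $b=(x+e)/2$ with
$|e|\le1/4$. As $e\in K'$, convexity gives $K'_b\supseteq\frac12K'_x=\frac14K_{2x}$.
Thus every symmetric part of $W(K-c)$ has width $O(nGL^2)$.
\end{proof}

\section{Learning the long directions}\label{sec:cover}
We now show how to find, from a few samples, an ellipsoid inside a narrow body
that accounts for the large variances of a distribution. The analysis needs an
integration by parts, which is unavailable for a density with a hard boundary. A
sum of a few independent samples admits an approximate one. We derive it from the
Stein kernel of Courtade, Fathi and Pananjady \cite{CFP19}.

\begin{lemma}\label{lem:stein}
Let $Y$ be the sum of $s$ independent copies of a log-concave vector with mean zero
and covariance $\Sigma\succ0$. For every smooth $1$-Lipschitz map $F:\R^n\to\R^n$
with Jacobian $DF$,
\[
\E\tr(\Sigma\,DF(Y))\le\sqrt{\tr\Sigma\cdot\E|F(Y)|^2}
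+\sqrt n\,e^{-s/(2\Gamma)}\tr\Sigma\enspace.
\]
\end{lemma}

\begin{proof}
Write $Y=\Sigma^{1/2}\bar Z$ with $\bar Z=Z_1+\dots+Z_s$, where the $Z_i$ are copies
of a vector $Z$ with identity covariance. By Fact~\ref{fact:lc}(c), the functional
$\nabla f\mapsto\E[\ip Z\theta f(Z)]$ has $L^2$ norm at most $\sqrt\Gamma|\theta|$.
The Riesz representation theorem gives a matrix field $\tau$ such that, for all
$\theta$ and all Lipschitz $f$,
\begin{equation}\label{eq:kernel}
\E[\ip Z\theta f(Z)]=\E\ip{\tau(Z)\theta}{\nabla f(Z)},\qquad
\E|\tau(Z)\theta|^2\le\Gamma|\theta|^2\enspace.
\end{equation}
Taking $f$ linear shows that $\E\tau(Z)=I$.

Let $\theta_0$ be a unit vector and put
$\theta_i=\theta_{i-1}-\Gamma^{-1}\tau(Z_i)\theta_{i-1}$. The vector $\theta_{i-1}$
is independent of $Z_i$, so expanding the square gives
$\E|\theta_i|^2\le(1-1/\Gamma)^i$. Applying \eqref{eq:kernel} to $Z_i$, with the
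other summands fixed, gives
\[
\E\ip{\theta_{i-1}-\theta_i}{\nabla f(\bar Z)}
=\Gamma^{-1}\E[\ip{Z_i}{\theta_{i-1}}f(\bar Z)]\enspace.
\]
The variables $\ip{Z_i}{\theta_{i-1}}$ are martingale differences. Their sum has
second moment at most $\sum_{i\ge0}(1-1/\Gamma)^i=\Gamma$. Summing over $i$ and
using Cauchy--Schwarz,
\[
\E\ip{\theta_0}{\nabla f(\bar Z)}\le\sqrt{\E f(\bar Z)^2}
+e^{-s/(2\Gamma)}\sup|\nabla f|\enspace.
\]
Work in an eigenbasis of $\Sigma$, with eigenvalues $\sigma_j^2$. Take
$\theta_0=e_j$ and $f(z)=F_j(\Sigma^{1/2}z)$ to get
\[
\sigma_j\,\E\,\partial_jF_j(Y)\le\sqrt{\E F_j(Y)^2}+e^{-s/(2\Gamma)}\sqrt{\tr\Sigma}\enspace.
\]
Multiply by $\sigma_j$, sum over $j$, and apply Cauchy--Schwarz once more.
\end{proof}

In Algorithm~\ref{alg:cover}, $\Pi$ denotes Euclidean projection onto the body
$M^{-1/2}T$.

\begin{algorithm}[ht]
\caption{Learn Long$(\mu,\rho)$}\label{alg:cover}
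\textbf{Input:} A $w$-narrow body $K$, samples from a log-concave density $\mu$ on $K$, and $1\le\rho\le w$.\\
\textbf{Output:} A point $c\in K$ and a matrix $S\succeq0$ as in Theorem~\ref{thm:cover}.
\begin{algorithmic}[1]
\State $c\gets$ half the average of $L^{10}$ samples, \ $T\gets L^7K_c$, \ $M\gets I$, \ $N\gets\lceil L^{12}w/\rho\rceil$
\For{$L^2$ rounds}
  \State $Y\gets M^{-1/2}\sum_{i=1}^{L^4}(X_i-X_i')/\sqrt2$, for fresh samples $X_i,X_i'$
  \State $v_i\gets\Pi(Y+\rho g_i)-Y$ for $i=1,\dots,N$, with fresh Gaussians $g_i$
  \State $\widehat C\gets\frac1N\sum_iv_iv_i^T$
  \State $M\gets M^{1/2}(I+64\widehat C/\rho^2)M^{1/2}$
\EndFor
\State \Return $c$ and $S=(M-I)/L^{18}$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:cover}
Let $\mu$ have covariance $\Sigma$. Learn Long uses $\tO(1)$ samples and
$\tO(nw/\rho)$ quantum queries, and w.h.p.
\[
\rho\,S^{1/2}B\subseteq K_c\qquad\text{and}\qquad
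\tr\big((I+S)^{-1}\Sigma\big)=\tO(\rho w)\enspace.
\]
\end{theorem}

\begin{proof}
\emph{The body $T$.} Let $m$ be the mean of $\mu$. A sample $X$ has
$\|X-m\|_{K-m}\le1$, so $\E\|\Sigma^{1/2}g\|_{K-m}=O(L)$ by
Fact~\ref{fact:lc}(d). Since $g$ is symmetric, also
$\E\|\Sigma^{1/2}g\|_{K_m}=O(L)$. By Fact~\ref{fact:lc}(d) and (b), a log-concave
vector with mean zero and covariance $t\Sigma$ has $K_m$-norm $O(\sqrt t\,L^4)$
w.h.p. In particular $2c-m\in K_m/2$, so $K_{2c}\supseteq K_m/2$. Since
$B\subseteq K$, it follows that $K_c$ contains both $K_m/4$ and $B/2$. The same
estimate with $t=L^4$ shows that in every round $Y\in M^{-1/2}T$ w.h.p. Also
$M\succeq I$, so $\omega(M^{-1/2}T)\le w'$, where $w'=L^7w$.

\emph{Containment and cost.} Every vector $M^{1/2}v_i$ lies in $2T$. The matrix
$M-I$ is $64/\rho^2$ times a sum of at most $L^2$ averages of outer products of
these vectors. Comparing support functions gives
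$(M-I)^{1/2}B\subseteq(16L/\rho)T$, which proves the first claim. It also shows
that $M^{-1/2}T$ lies between balls of radii $n^{-O(1)}$ and $n^{O(1)}$. Membership
in this body takes two queries to $K$, so each projection costs $\tO(n)$ by
Lemma~\ref{lem:bv}. The projections have negligible error. The constants here and
below leave room for it, and we omit it from the notation.

\emph{One round.} Let $\Sigma'=M^{-1/2}\Sigma M^{-1/2}$ and $\phi=\tr\Sigma'$. The
round replaces $\phi$ by
\[
\phi^+=\tr\big((I+64\widehat C/\rho^2)^{-1}\Sigma'\big)\le\phi\enspace.
\]
Define $F(y)=y-\E\,\Pi(y+\rho g)$ and $J(y)=I-DF(y)$. The map $\Pi$ is
$1$-Lipschitz and is the gradient of a convex function. Hence $J(y)$ is symmetric
with $0\preceq J(y)\preceq I$, and $F$ is smooth and $1$-Lipschitz.

Condition on $Y=y\in M^{-1/2}T$, and let $v=\Pi(y+\rho g)-y$. The optimality
condition for the projection, tested at $y$, reads $|v|^2\le\rho\ip gv$. Therefore
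\begin{equation}\label{eq:denoise}
|F(y)|^2\le\E|v|^2\le\rho w'\enspace.
\end{equation}
Gaussian integration by parts gives $\E[vg^T]=\rho J(y)$. By Bessel's inequality,
$C:=\E[vv^T]\succeq\rho^2J(y)^2$.

The length $|v|$ is a $\rho$-Lipschitz function of $g$, and $\rho\le w'$. So
$|v|^2=O(L^2\rho w')$ w.h.p., and truncating $v$ at this length changes $C$
negligibly. After truncation, the matrices $I+64v_iv_i^T/\rho^2$ have norm
$O(L^9w/\rho)$ and mean at least $I$. Normalize them by their mean. The matrix
Chernoff bound \cite{Tro12} says that an average of $N$ independent positive
semidefinite matrices with mean $I$ and norm at most $r$ is at least $\frac34I$,
except with probability $ne^{-N/(32r)}$. Thus w.h.p.
\[
I+64\widehat C/\rho^2\succeq\tfrac12(I+64C/\rho^2)\succeq\tfrac12(I+64J(y)^2)\enspace.
\]
For $0\le h\le1$ we have $2/(1+64h^2)\le\frac18+4(1-h)$, as one sees by treating
$h\ge\frac12$ and $h<\frac12$ separately. So w.h.p.
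\[
\phi^+\le\phi/8+4\tr(\Sigma'\,DF(Y))\enspace.
\]

Now average over $Y$, which is independent of $F$. All quantities involved are
polynomially bounded, so the events of negligible probability contribute
negligibly. In particular \eqref{eq:denoise} gives $\E|F(Y)|^2\le2\rho w'$.
Lemma~\ref{lem:stein} with $s=L^4$ yields
\[
\E\phi^+\le\phi/8+4\sqrt{2\rho w'\phi}+1\enspace.
\]
If $\phi\ge5000\rho w'$, the right side is at most $\phi/4$, and the round halves
$\phi$ with probability at least $1/2$. Initially $\phi\le9w^2$. After $L^2$ rounds,
w.h.p.\ $\tr(M^{-1}\Sigma)\le5000\rho w'$. The second claim follows because
$I+S\succeq M/L^{18}$.
\end{proof}

\section{A quantum algorithm for volume estimation}\label{sec:vol}
A $w$-narrow body may have radius about $w\ge n$, so Lemma~\ref{lem:cool} applied
directly would cost at least $n^2$. We use that lemma only at a smaller radius $R$.
We maintain an ellipsoid inside $K$, and in each round we do the following.
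\begin{enumerate}
\item In coordinates where the ellipsoid is $B$, choose a Gaussian weight on $K$
under which the typical distance from the origin is about $R$.
\item Apply Learn Long to the weighted distribution.
\item Enlarge the ellipsoid using what was learned.
\end{enumerate}
After step 3, the old distribution has radius much less than $R$. The next
distribution therefore has more room, and its entropy is larger.

\subsection{Auxiliary subroutines}
\begin{lemma}[Choose Weight]\label{lem:weight}
Let $B\subseteq K$ and $1\le R\le n^{O(1)}$. With $\tO(nR)$ quantum queries one can
w.h.p.\ find $\lambda\in[0,100n]$ such that $\E_{\mu_\lambda}|x|^2=O(R^2)$, and
either $\lambda=0$ or $\E_{\mu_\lambda}|x|^2\ge R^2/8$. Each sample of
$\mu_\lambda$ then costs $\tO(nR)$ queries.
\end{lemma}

\begin{proof}
Let $f(\lambda)$ be the probability of $RB$ under $\mu_\lambda$ conditioned on
$L^2RB$. Lemma~\ref{lem:cool}, applied to $K\cap L^2RB$, lets us estimate
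$f(\lambda)$ to within $0.05$. If the estimate at $0$ is at least $0.8$, output
$0$. Otherwise note that $f(100n)$ is nearly $1$. Bisect, keeping an interval whose
left end has estimate below $0.8$ and whose right end has estimate at least $0.8$.
When its length is below $1/(100L^4R^2)$, the function $f$ varies on it by at most
$0.02$, and we output the right end. In both cases $f(\lambda)\ge0.75$. In the
second case also $\mu_\lambda(RB)\le f(\lambda)\le0.87$, which gives the lower bound.

We claim that $\mu_\lambda(RB)\ge2/3$. If not, then by continuity there is
$r\ge L^2R$ such that $\mu_\lambda$ conditioned on $rB$ gives $RB$ probability
exactly $2/3$. By Fact~\ref{fact:lc}(b) this conditional measure has negligible
mass outside $L^2RB$, which contradicts $f(\lambda)\ge0.75$. Now
Fact~\ref{fact:lc}(b) applies to $\mu_\lambda$ itself. It bounds the second moment,
and shows that conditioning on $L^2RB$ changes $\mu_\lambda$ negligibly.
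\end{proof}

\begin{lemma}[Merge]\label{lem:merge}
Let $K$ be $w$-narrow, $1\le k\le\rho\le w$ and $0\le t\le k$. For $1\le u\le t$,
let $(c_u,S_u)$ be the output of Learn Long$(\nu_u,\rho)$, and let $x_u$ be a fresh
sample of $\nu_u$. Define
\[
z=\frac1{10k}\sum_{u\le t}(2c_u+x_u),\qquad
M=\frac1{100}\left(I+\sum_{u\le t}\Big(S_u+\frac{c_uc_u^T+x_ux_u^T}{k^2}\Big)\right).
\]
Then w.h.p.\ $z+M^{1/2}B\subseteq K$, $|z|_M^2\le5k$, and
$\E_{\nu_u}|x|_M^2=\tO(\rho w+k^2)$ for every $u\le t$.
\end{lemma}

\begin{proof}
The ellipsoid of a sum of positive semidefinite matrices lies in the Minkowski sum
of their ellipsoids. Also $S_u^{1/2}B\subseteq K_{c_u}/k$ by
Theorem~\ref{thm:cover}. Hence
\[
z+M^{1/2}B\subseteq\frac B{10}+\frac1{10k}\sum_{u\le t}
\big((c_u+K_{c_u})+[0,2c_u]+[0,2x_u]\big)\subseteq\frac6{10}K\subseteq K\enspace.
\]
If $M\succeq\sum_iv_iv_i^T$, then $|\sum_i\alpha_iv_i|_M^2\le\sum_i\alpha_i^2$.
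Applying this to the vectors $c_u/(10k)$ and $x_u/(10k)$ gives $|z|_M^2\le5k$ and
$|x_u|_M\le10k$.

Let $m_u$ be the mean of $\nu_u$. Theorem~\ref{thm:cover} gives
$\E_{\nu_u}|x-m_u|_{I+S_u}^2=\tO(\rho w)$. As $x_u$ is fresh, Fact~\ref{fact:lc}(b)
gives $|x_u-m_u|_{I+S_u}^2=\tO(\rho w)$ w.h.p. The last claim follows from
$M\succeq(I+S_u)/100$ and $x=(x-m_u)+(m_u-x_u)+x_u$.
\end{proof}

\subsection{The rounding subroutine}
In Algorithm~\ref{alg:round}, $\Lambda$ is a sufficiently large fixed power of $L$.
Learn Long and Merge always work in the original, narrow, coordinates.

\begin{algorithm}[ht]
\caption{Round}\label{alg:round}
\textbf{Input:} A $w$-narrow body $K$.\\
\textbf{Output:} A pair $(z,M)$ as in Lemma~\ref{lem:round}.
\begin{algorithmic}[1]
\State $k\gets\lfloor w^{2/11}\rfloor$, \ $\rho\gets w/k^4$, \ $R_0\gets\Lambda w/k^2$, \ $R\gets4\sqrt k\,R_0$, \ $(z_1,M_1)\gets(0,I/100)$
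\For{$t=1$ to $k$}
  \State $\lambda_t\gets$ Choose Weight for the body $M_t^{-1/2}(K-z_t)$ and radius $R$
  \State \textbf{if} $\lambda_t=0$ \textbf{then return} $(z_t,M_t)$
  \State Let $\nu_t$ have density proportional to $\exp(-\lambda_t|x-z_t|_{M_t}^2/2)\,1_K(x)$
  \State $(c_t,S_t)\gets$ Learn Long$(\nu_t,\rho)$, \ $x_t\gets$ a fresh sample of $\nu_t$
  \State $(z_{t+1},M_{t+1})\gets$ Merge of the triples $(c_u,S_u,x_u)$ with $u\le t$
\EndFor
\State \Return $(z_k,M_k)$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:round}
Round makes $\tO(nw^{10/11})$ quantum queries. W.h.p.\ its output satisfies
$z+M^{1/2}B\subseteq K$ and $\E|X^*-z|_M^2=O(R^2)$, where $X^*$ is uniform on $K$
and $R=\tO(w^{8/11})$.
\end{lemma}

\begin{proof}
The cost is $k\cdot\tO(nR+nw/\rho)=\tO(nw/\sqrt k+nk^5)=\tO(nw^{10/11})$. We have
$\rho\ge k$, so Lemma~\ref{lem:merge} applies and gives the containment. If some
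$\lambda_t=0$, Lemma~\ref{lem:weight} finishes the proof. Suppose then that every
$\lambda_t$ is positive.

Write $|\cdot|_t$ and $\ip\cdot\cdot_t$ for the norm and inner product defined by
$M_t^{-1}$. These norms decrease with $t$. Let $X_t\sim\nu_t$. Since
$\rho w+k^2\le2w^2/k^4$, Lemmas~\ref{lem:weight} and~\ref{lem:merge} give, for
large enough $\Lambda$,
\begin{equation}\label{eq:moments}
\frac{R^2}8\le\E|X_t-z_t|_t^2=O(R^2),\qquad
\E|X_t-z|_{t+1}^2\le R_0^2\quad\text{for }z\in\{z_t,z_{t+1}\}\enspace.
\end{equation}
Let $h$ denote differential entropy and put $D_t=\ln\vol(K)-h(\nu_t)\ge0$. This is
the relative entropy of $\nu_t$ from the uniform distribution. Among all densities
$\nu$ on $K$, the density $\nu_t$ minimizes
\[
\mathcal F_t(\nu)=\tfrac12\lambda_t\,\E_\nu|x-z_t|_t^2-h(\nu)\enspace.
\]
We use this fact twice.

First, compare $\nu_t$ with $\nu_{t-1}$. By \eqref{eq:moments}, for $t\ge2$,
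\begin{equation}\label{eq:gain}
D_{t-1}-D_t\ge\tfrac12\lambda_t(R^2/8-R_0^2)\ge\lambda_tR^2/32\enspace.
\end{equation}

Second, couple $X_t$ with $X^*$ as in Fact~\ref{fact:mccann}. The point
$(1-s)X_t+sX^*$ lies in $K$, and its entropy is at least $h(\nu_t)+sD_t$. Compare
its law with $\nu_t$ in $\mathcal F_t$, divide by $s$, and let $s\to0$. This gives
\begin{equation}\label{eq:deficit}
D_t\le\lambda_t\,\E\ip{X_t-z_t}{X^*-X_t}_t
\le\lambda_t\big(\E\ip{X_t-z_t}{X^*}_t+2k\big)\enspace,
\end{equation}
where we used $-\ip{X_t-z_t}{X_t}_t\le|z_t|_t^2/4\le2k$. In particular
$D_1\le n^{O(1)}$.

To bound the inner product, split $M_t^{-1}=\Delta_t+M_{t+1}^{-1}$, so that
$0\preceq\Delta_t\preceq M_t^{-1}$. Put $b_t^2=\E\ip{X^*}{\Delta_tX^*}$. Since
$K\subseteq3wB$, we have $|X^*|_{t+1}\le|X^*|_1\le30w$. Cauchy--Schwarz on each part,
with \eqref{eq:moments}, gives
\[
\E\ip{X_t-z_t}{X^*}_t\le O(R)\,b_t+30R_0w\enspace.
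\]
The matrices $\Delta_t$ telescope, so $\sum_tb_t^2\le900w^2$. Hence at least half of
the rounds have $b_t=O(w/\sqrt k)$. In such a round \eqref{eq:deficit} gives
$D_t=O(\lambda_tRw/\sqrt k)$. If also $t\ge2$, then \eqref{eq:gain} gives
\[
D_{t-1}-D_t\ge\Omega\big(R\sqrt k/w\big)\,D_t=\Omega(\Lambda/k)\,D_t\enspace.
\]
In the other rounds $D_t$ does not increase, again by \eqref{eq:gain}. As
$k\ge\Lambda\ge L^2$, we conclude that $D_k\le D_1e^{-\Omega(\Lambda)}$ is
negligible.

By Pinsker's inequality, $\nu_k$ is negligibly far from uniform in total variation.
Thus $|X^*-z_k|_k=O(R)$ with probability at least $2/3$, and
Fact~\ref{fact:lc}(b) bounds the second moment.
\end{proof}

\subsection{Estimating the volume}
\begin{theorem}\label{thm:main}
Let $B\subseteq K\subseteq\kappa B$ be a convex body in $\R^n$, and let
$0<\eps<1/2$. There is a quantum algorithm that, with probability at least $2/3$,
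estimates $\vol(K)$ to relative error $\eps$ using
\[
\tO\left(n^{31/16}+\frac{n^{7/4}}{\sqrt\eps}+\frac{n^{3/2}}\eps\right)
\]
membership queries.
\end{theorem}

\begin{proof}
Let $1\le G\le n^{1/32}$, to be fixed below. Every change of coordinates we make
has a known determinant, so it is enough to find the volume of the final body.

Apply Theorem~\ref{thm:narrow} to make $K$ $w$-narrow with $w=\tO(nG)$, at a cost of
$\tO(n^2/G^2)$. Then run Round, at a cost of $\tO(nw^{10/11})\le\tO(n^{31/16})$. By
Lemma~\ref{lem:round} and Fact~\ref{fact:lc}(b), the body $M^{-1/2}(K-z)$ contains
$B$, and a negligible fraction of it lies outside a ball of radius
$\tO(w^{8/11})$. So Lemma~\ref{lem:cool} gives uniform samples of $K$ for
$\tO(nw^{8/11})$ queries each.

Next run Learn Long on the uniform distribution, in the narrow coordinates, with
$\rho=G^3$. This takes $\tO(1)$ samples and $\tO(nw/\rho)=\tO(n^2/G^2)$ further
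queries. Lemma~\ref{lem:merge} with $t=k=1$ gives coordinates in which $K$ contains
$B$ and a uniform point has second moment $\tO(\rho w)=\tO(nG^4)$. By
Fact~\ref{fact:lc}(b), intersecting with a ball of radius $\tO(\sqrt n\,G^2)$ loses
a negligible fraction of the volume. Lemma~\ref{lem:cool} estimates the volume of
the intersection with $\tO(n^{3/2}G^2/\eps)$ queries.

All steps succeed w.h.p., and the total cost is
\[
\tO\big(n^{31/16}+n^2/G^2+n^{3/2}G^2/\eps\big)\enspace.
\]
If $\eps\ge n^{-3/8}$, take $G^2=n^{1/16}$; every term is then at most
$n^{31/16}$. If $n^{-1/2}\le\eps<n^{-3/8}$, take $G^2=n^{1/4}\sqrt\eps$; the last
two terms then equal $n^{7/4}/\sqrt\eps$. If $\eps<n^{-1/2}$, take $G=1$; then
$n^2\le n^{3/2}/\eps$.
\end{proof}

\begin{corollary}\label{cor:sep}
There are a constant $\eps>0$ and a polynomial $\kappa(n)$ for which volume
estimation has bounded-error quantum query complexity $\tO(n^{31/16})$ and
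bounded-error randomized query complexity $\widetilde\Omega(n^2)$.
\end{corollary}

\begin{proof}
The upper bound is Theorem~\ref{thm:main}. The lower bound, for such $\eps$ and
$\kappa$, is the theorem of Rademacher and Vempala \cite{RV08}.
\end{proof}

\section{Concluding remarks}\label{sec:end}
Rounding with normal vectors brings the quantum query complexity of volume
estimation below the classical lower bound. Three questions remain.
\begin{enumerate}
\item For constant $\eps$, the exponent of $n$ lies between $1$ and $31/16$. A body
of radius $\tO(\sqrt n)$ needs only $\tO(n^{3/2})$ queries by
Lemma~\ref{lem:cool}. Is that enough for every body?
\item Round uses polynomially many rounds, and each restarts the annealing. Can
the number of rounds be made polylogarithmic?
\item Our algorithm never approximates the covariance matrix of $K$. Classically,
putting $K$ in near-isotropic position takes $\widetilde\Theta(n^3)$ queries
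\cite{LPST26}. Does that task need $\widetilde\Omega(n^2)$ quantum queries? If so,
it is strictly harder than volume estimation.
\end{enumerate}

\end{document}
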